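# Ranges, periods, and Sturm connection graphs for monotone delayed feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which equilibria and periodic orbits of the scalar delay equation
$$\dot y(t)=f(y(t),y(t-1))\tag{$*$}$$
are joined by heteroclinic orbits. The feedback is monotone: either $\partial_2f>0$, or $\partial_2f<0$ with a single equilibrium, at which $\partial_1f+\partial_2f<0$. Two such elements are connected if, and only if, they are *adjacent*. This condition only involves ranges and periods. No symmetry, dissipativeness, or hyperbolicity is assumed.

For dissipative hyperbolic equations we then classify all connection graphs by weighted patterns of nested circles, and we realize every pattern. For positive feedback, the resulting graphs are exactly those of the Sturm global attractors of $\partial_tu=\partial_x^2u+g(u,\partial_xu)$ on the circle.

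## 1 Introduction

The global attractors of dissipative scalar parabolic equations
$$\partial_tu=\partial_x^2u+g(x,u,\partial_xu),\qquad 0<x<1,\tag{1.1}$$
are named after Sturm, because the difference of two solutions cannot gain sign changes. Consider Neumann boundary conditions and hyperbolic equilibria. The two orders of the equilibria at $x=0$ and $x=1$ then decide which of them are connected [FuR91, FR96, Wo02], and all possible pairs of orders are known [FR99]. Fiedler and Rocha [FR22] showed that these orders carry the same information as the signed Thom-Smale complex of the attractor. For $g=g(u,\partial_xu)$ on the circle, where rotating waves appear, the connection graphs were determined in [FRW04, FRW12].

A second classical family with such a nodal property consists of the delay equations
$$\dot y(t)=f(y(t),y(t-1))\tag{1.2}$$
with monotone feedback. Rocha, Fiedler, and López-Nieto [RFL25] draw attention to the unexplained similarity of the two families. They match the connection graphs in one example, the Vas tulip. The parabolic theory does not transfer directly: it starts from a planar ODE for the waves and deforms the problem to a gradient case.

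For negative feedback, Fiedler and Mallet-Paret [FM89] found connections between the Morse sets of [MP88], each of which may contain many periodic orbits. McCord and Mischaikow [MM96] obtained a semiconjugacy onto a model flow. The slowest oscillations have been analyzed in great detail; see [Wa95] for negative feedback, and [KWW99, KV11, KV16, Va17] for positive feedback. Closest to our aim is the thesis of López-Nieto [LN23]. It enumerates connection graphs for negative feedback with even-odd symmetry, where the periodic orbits do solve a planar ODE. For branches of periodic orbits without symmetry see [LN25].

Throughout, $f\in C^1(\mathbb R^2)$ satisfies one of the following two assumptions.

- **(+)** $\partial_2f>0$.
- **(−)** $\partial_2f<0$, the only equilibrium is $y=0$, and $\partial_1f(0,0)+\partial_2f(0,0)<0$.

Wright's equation, in logarithmic coordinates, satisfies (−).

We next collect the background which we use. The phase space $X=C([-1,0])$ contains the histories $y_t=y(t+\cdot)$. Solutions defined for all real $t$ are called *entire*. A *critical element* $r$ is an equilibrium or a nonconstant periodic orbit. We write $v\in r$ for the solutions on $r$, and $I(r)=[\min v,\max v]$ for their *range*. We write $p\leadsto q$ if some solution converges to $p$ backward, and to $q\ne p$ forward, in time. These relations are the edges of the *connection graph*.

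The *levels* are the integers $0,2,4,\dots$ in case (+), and $1,3,5,\dots$ in case (−). The *zero number* $z(\varphi)$ of $0\ne\varphi\in X$ is the number of its sign changes, rounded up to a level. It is lower semicontinuous. Let $\Pi\varphi=(\varphi(0),\varphi(-1))$. We call $\varphi\in C^1$ *regular* if $\Pi\varphi\ne0$, all zeros of $\varphi$ are simple, and $z$ is constant on a $C^1$-neighborhood of $\varphi$. A regular $\varphi$ has at most $z(\varphi)$ zeros.

Differences of solutions, and solutions of variational equations, satisfy
$$\dot w(t)=a(t)w(t)+b(t)w(t-1),\tag{1.3}$$
where $a,b$ are continuous and $b$ has the sign of the feedback. We rely on three published results.

**(B1)** [MS96a; KWW99, Appendix VI]. For nonzero solutions of (1.3), $w_t$ never vanishes and $z(w_t)$ is nonincreasing. If $z(w_t)$ is finite and constant on $[t_0-5,t_0]$, then $w_{t_0}$ is regular.

**(B2)** [MS96a; MN13, Theorem 5.1]. Each critical element has infinitely many Floquet multipliers $|\mu_0|\ge|\mu_1|\ge\dots$, repeated with algebraic multiplicity. For equilibria we use the time-one map. For every level $m$ we have $|\mu_m|>|\mu_{m+1}|$. Nonzero real sums $w$ of generalized Floquet solutions for $\mu_j,\dots,\mu_k$ satisfy $j\le z(w_t)\le k+1$.

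**(B3)** [MS96b; see also KV11]. The forward or backward limit set of a bounded solution is either a single periodic orbit, or else the limit sets of all solutions in it consist of equilibria.

The *Morse index* $i(r)$ counts the multipliers with $|\mu|>1$, and $d(r)$ counts those with $|\mu|\ge1$. Thus $r$ is *hyperbolic* if $d=i$, for an equilibrium, and if $d=i+1$, for a periodic orbit. A solution which converges to a hyperbolic $r$ approaches some $v\in r$ exponentially, its *asymptotic phase*; see [HV93].

The characteristic equation $\lambda=\partial_1f+\partial_2f\,e^{-\lambda}$ of an equilibrium has exactly one real root in case (+), and that root is dominant. In case (−), zero is not a root and the number of positive roots is even. Hence
$$\text{the Morse index of an equilibrium is never a positive level.}\tag{1.4}$$

Our task is to derive the connection graph from the critical elements, and to say which graphs occur. Two facts from lemma 2.1 prepare the answer. First, the ranges of two distinct critical elements are either disjoint or strictly nested. We say that $o$ *encloses* $c$ if $I(c)\subset\operatorname{int}I(o)$. Second, each periodic orbit $r$ with minimal period $\tau$ has a unique *level* $\ell(r)\ge1$ such that
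$$\ell(r)-1\le 2/\tau\le\ell(r).\tag{1.5}$$

**1.1 Definition.** Two distinct critical elements are *adjacent* in the following two cases.

1. One of them, $o$, encloses the other, $c$. No periodic orbit of level $\ell(o)$ encloses $c$ and is enclosed by $o$.
2. Their ranges are disjoint, and the open gap between the ranges contains no equilibrium.

This adapts the adjacency of [Wo02, FRW04]. The ranges take over the role of the boundary orders.

**1.2 Theorem.** *Assume (+) or (−). Every bounded entire solution of (1.2) lies on a critical element, or is heteroclinic between two distinct ones.*

*Two distinct critical elements $p,q$ are connected if, and only if, they are adjacent. In that case exactly one of $p\leadsto q$ and $q\leadsto p$ holds. If both are hyperbolic, the connection strictly lowers the Morse index.*

We call (1.2) *dissipative* if it has a compact global attractor $\mathcal A$, and *hyperbolic* if all critical elements are hyperbolic.

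**1.3 Definition.** A *pattern* consists of finitely many points on a line, and of finitely many disjoint circles centered on that line. Each circle avoids the points and surrounds at least one of them. Each complementary region of the circles carries an integer *weight* $\ge0$. The two weights along any circle differ by exactly 2.

- A pattern is *positive* if its points are $e_0<\dots<e_{2k}$, the first and the last point inside any circle have odd subscripts, and all points with even subscripts lie in regions of weight 1.
- A pattern is *negative* if it has a single point and its unbounded region has weight 0.

The *level* $\ell$ of a circle is the mean of its two weights. Its *index* is $\ell-1$ if the inner weight is larger, and $\ell$ otherwise. The index of a point is the weight of its region, except that $e_0,e_2,\dots,e_{2k}$ in a positive pattern have index 0.

The *graph of the pattern* joins adjacent points and circles, with diameters on the line in place of ranges. Edges are directed towards lower index.

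**1.4 Theorem.** *(i) Let (1.2) be dissipative and hyperbolic. Then its equilibria and periodic orbits, with their nesting, levels, and Morse indices, form a pattern of the same sign as the feedback. The connection graph is the graph of that pattern.*

*(ii) Every positive pattern and every negative pattern occurs in this way.*

**1.5 Corollary.** *The connection graphs of dissipative hyperbolic equations (1.2) with positive feedback are exactly the connection graphs of dissipative hyperbolic equations (1.1) on the circle, with $g=g(u,\partial_xu)$.*

Section 2 computes the zero numbers between critical elements and near them. Section 3 proves theorem 1.2. The main step is proposition 3.2: given two solutions with constant zero number $m$, a third one passes through any prescribed point of the $\Pi$-plane and has zero number $m$ relative to both. Section 4 derives the weights from a parity rule. Section 5 realizes all patterns by a singular limit.

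For a first example take five points. Let the circles $r_-$ and $r_+$ surround $e_1$ and $e_3$, respectively. Let $p$ surround both circles, and let $q$ surround $p$. From the outside, assign the weights $1,3,1,3$. All four circles have level 2, and the edges are
$$p\leadsto q,r_\pm,e_0,e_2,e_4;\qquad q\leadsto e_0,e_4;\qquad e_1\leadsto r_-,e_0,e_2;\qquad r_-\leadsto e_0,e_2,$$
together with their mirror images for $e_3$ and $r_+$. The six targets of $p$ are those found in [KV16] for a specially constructed feedback.

## 2 Ranges and levels

In this section we read zero numbers off ranges and periods. We then exclude homoclinic orbits, without hyperbolicity.

Convergence of solutions means $C^1$-convergence on compact time intervals. Suppose $w^n\to w\ne0$, where $w$ solves an equation (1.3). Then
$$z(w^n_t)=m\ \text{ for each $t$ and all large }n\quad\Longrightarrow\quad z(w_t)\equiv m.\tag{2.1}$$
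Indeed $z(w_t)\le m$, by semicontinuity. By (B1), $w_t$ is therefore regular for large $t$, and there $z(w_t)=m$. Monotonicity gives (2.1).

We also note that a bounded entire solution $w\ne0$ of (1.3), with bounded coefficients, has finite zero number. Otherwise its zeros accumulate at some $t_*$. By Rolle's theorem for $e^{-\int a}w$, they accumulate at every $t_*-j$, $j\in\mathbb N$. Gronwall's inequality for $\sup_{j\ge0}|w(t_*-j+s)|$ then gives $w=0$.

Much of the next lemma is contained in [MS96b].

**2.1 Lemma.** *Let $p\ne q$ be critical elements.*

*(i) All differences $v_t-\tilde v_t$, with $v\in p$ and $\tilde v\in q$, are regular and have the same zero number $z(p,q)$. Differences of distinct solutions on a periodic orbit $p$ are regular, with zero number $\ell(p)$. The sets $\Pi p,\Pi q$ are disjoint points or Jordan curves.*

*(ii) If $\Pi q$ lies inside $\Pi p$, then $p$ encloses $q$ and $z(p,q)=\ell(p)$. If neither lies inside the other, then the feedback is positive, the ranges are disjoint, and $z(p,q)=0$.*

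*(iii) A periodic orbit $p$ encloses an equilibrium $e$. For $v\in p$, both $v-e$ and $\dot v$ change sign twice per period. The trivial multiplier is $\mu_{\ell-1}$ or $\mu_\ell$, where $\ell=\ell(p)$, and*
$$\ell-1\le i(p)\le\ell\le d(p)\le\ell+1.\tag{2.2}$$

**Proof:** Let $w$ be one of the differences in (i). Its zero number is finite, so $w_t$ is regular for large $t$. By quasiperiodicity, $w(t_n+\cdot)\to w$ for some $t_n\to-\infty$. Hence $z(w_t)\equiv m$ is constant, and all $w_t$ are regular. The pairs of solutions in question form a connected set, so $m$ does not depend on the pair. The claims on $\Pi p,\Pi q$ follow from $\Pi w_t\neq0$.

Let $\rho\ge0$ be the mean number of turns of $\Pi w_t$ around the origin, per unit time. At a zero of $w$ we have $\dot w(t)=b(t)w(t-1)$. Therefore $\Pi w_t$ always crosses the vertical axis in the same sense of rotation, and the zeros of $w$ have density $2\rho$. Each unit interval contains $m-1$ or $m$ zeros. Thus
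$$m-1\le2\rho\le m,$$
and $\rho$ determines the level $m$.

Let $p$ have minimal period $\tau$. A chord of the Jordan curve $\Pi p$ turns once when its two distinct end points travel once around the curve. This gives $\rho=1/\tau$ for differences on $p$, and proves (1.5) and (i). If $\Pi q$ lies inside $\Pi p$, then again $\rho=1/\tau$, and clearly $I(q)\subset\operatorname{int}I(p)$. If neither lies inside the other, then $\rho=0$. In case (+) this gives $m=0$, and regularity makes the ranges disjoint.

At the two extrema of $v\in p$ we have $\dot v=0$. By monotonicity of $f$, the function $y\mapsto f(y,y)$ therefore has a zero $e\in I(p)$. For $w=v-e$ we get $\rho>0$, so $p$ encloses $e$. In case (−), all curves thus surround the origin and are nested. This proves (ii).

One turn per period means two zeros per period. Difference quotients and (2.1) show that $\dot v$ has two sign changes per period, and that $z(\dot v_t)=\ell$. Now (B2) completes the proof of (iii). ∎

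Suppose $y$ and $\tilde y$ converge to $p$ and $q\ne p$, in the same time direction. By regularity,
$$z(y_t-\tilde y_t)=z(p,q)\quad\text{eventually, in that direction.}\tag{2.3}$$

For equal limits we need a bound on decay. Estimates of the following type go back to [MP88]; see also [KWW99].

**2.2 Lemma.** *Let $w$ solve (1.3), with $|a|,|b|,1/|b|\le\Lambda$ and $z(w_t)\le m$ for $|t-t_0|\le m+5$. Then $\|w_{t_0-1}\|\le C\|w_{t_0}\|$, where $C$ only depends on $\Lambda$ and $m$.*

**Proof:** An integrating factor reduces the claim to $a=0$. Put $W_j(s)=w(s-j)$. Then $\dot W_j$ is a multiple of $W_{j+1}$, with a factor of fixed sign which is bounded away from zero and infinity. Suppose $|w|\le1$ on $J=[s_0-\frac12,s_0+\frac12]$, where $|s_0-t_0|\le1$. We claim a uniform bound on $N=|W_1(s_0)|$.

Each subinterval of $J$ of length $\lambda$ contains a point where $|W_j|\le C(j,\lambda)$. This follows by induction on $j$: choose such points in the two outer thirds, and apply the mean value theorem.

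Fix $\lambda=1/(2m+4)$ and suppose $N$ is large. We show inductively that $W_j$ takes $j$ values of alternating signs, and of modulus at least $c_jN$, within distance $(j-1)\lambda$ of $s_0$. Here $c_j>0$ does not depend on $N$. This holds for $j=1$.

Given these $j$ points, add one point on either side, within distance $j\lambda$ of $s_0$, where $|W_j|\le C(j,\lambda)\le c_jN/2$. The mean value theorem on the $j+1$ gaps provides the points for $W_{j+1}$. For $j=m+2$ we obtain $m+1$ sign changes in a unit interval. This contradiction bounds $N$.

Now let $\|w_{t_0}\|=1$. The equation bounds $w$ on $[t_0-1,t_0+1]$. Two applications of the claim extend the bound to $[t_0-2,t_0+1]$. ∎

As long as the hypotheses persist, iteration and Gronwall's inequality give
$$\|w_t\|\le Ce^{C|t-t_0|}\|w_{t_0}\|.\tag{2.4}$$

**2.3 Lemma.** *Let $y\ne v$ be solutions which converge to the same critical element $r$. Then, for all $t$,*
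$$z(y_t-v_t)\ge i(r)\ \text{ for forward convergence},\qquad z(y_t-v_t)\le d(r)\ \text{ for backward convergence}.$$
*If $r$ is hyperbolic and $v$ is the asymptotic phase of $y$, then these bounds improve to $z\ge d(r)$ and $z\le i(r)$, respectively.*

**Proof:** Let $w=y-v$. If $w$ does not tend to zero, it accumulates at a difference of distinct solutions on $r$. Then lemma 2.1 and (2.2) give the claim. So let $w$ tend to zero.

In the backward case choose $t_n\to-\infty$ such that $\|w_t\|\le\|w_{t_n}\|$ for $t\le t_n$. A subsequence of $w(t_n+\cdot)/\|w_{t_n}\|$ converges to an entire solution $\psi\neq0$ of a variational equation along $r$. It is bounded for $t\le0$. Hence it is a sum of Floquet solutions with $|\mu|\ge1$, and (B2) gives $z(\psi_t)\le d(r)$. Since some $\psi_t$ is regular, $z(w_{t_n+t})\le d(r)$ for large $n$. Monotonicity proves the claim.

In the forward case we may assume that $z(w_t)$ is eventually finite. Choose $t_n\to+\infty$ such that $\|w_t\|\le\|w_{t_n}\|$ for $t\ge t_n$. By (2.4) we again obtain an entire limit $\psi\ne0$. It grows at most exponentially for $t\to-\infty$, and is therefore a finite sum of Floquet solutions. It is bounded for $t\ge0$, so only $|\mu|\le1$ occurs. Thus $z(\psi_0)\ge i(r)$, and semicontinuity proves the claim.

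For an asymptotic phase, choose the $t_n$ with $e^{\kappa|t|}\|w_t\|$ in place of $\|w_t\|$, for small $\kappa>0$. Then $\psi$ decays exponentially, and $|\mu|=1$ does not occur. ∎

Comparing a heteroclinic solution with the solutions on its two limits, we obtain
$$p\leadsto q\ \Longrightarrow\ \begin{cases}d(p)\ge z(p,q)\ge i(q),&\text{always},\\ i(p)\ge z(p,q)\ge d(q),&\text{for hyperbolic }p,q.\end{cases}\tag{2.5}$$

**2.4 Lemma.** *No critical element has a homoclinic orbit, and $p\leadsto q\leadsto p$ is impossible. Forward limit sets of forward bounded solutions, and backward limit sets of bounded entire solutions, are single critical elements.*

**Proof:** We begin with a remark on spirals. Consider two half-infinite curves in the cylinder $(\mathbb R/\mathbb Z)\times(0,\infty)$ whose heights tend to zero. Suppose the lifted angle tends to $+\infty$ along the first, and to $-\infty$ along the second. Then the curves intersect.

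To see this, lift both curves and translate the second one far to the right. Both then cross the vertical strip between their starting points. On the left boundary, the first curve lies above the second. On the right boundary, the order is reversed. This forces an intersection.

Suppose $y$ is homoclinic to $r$. By the gaps in (B2), the interval $[i(r),d(r)]$ contains at most one level $m$. By lemma 2.3, any two distinct solutions among the shifts of $y$ and the solutions on $r$ have constant zero number $m$. Hence $t\mapsto\Pi y_t$ is injective and avoids $\Pi r$. If $m=0$, then $y$ itself is injective, which is absurd. If $r$ is periodic, the two ends of $\Pi y_t$ spiral along the same side of $\Pi r$. This contradicts the remark.

For an equilibrium $r=e$, the same contradiction arises once $y-e$ has infinitely many zeros in both time directions. For $m\ge2$ this is clear. Let $m=1$. By (B2), real characteristic roots can only belong to $\mu_0,\mu_1$. By (−), they would both be positive or both be negative, contrary to $i\le1\le d$. So there are no real roots. The limits $\psi$ in the proof of lemma 2.3 therefore change sign, which provides the required zeros.

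Next suppose $y$ and $\tilde y$ connect $p$ and $q$ in opposite directions. By (2.3), any shift of $y$ has constant zero number $z(p,q)$ relative to $\tilde y$. If $z(p,q)=0$, this is impossible because $y-\tilde y$ changes sign. Otherwise let $o$ be the outer one of $p,q$. By (2.2), (2.3), and lemma 2.3, both solutions have constant zero number $\ell(o)$ relative to every solution on $o$. Their projections are thus disjoint spirals inside $\Pi o$, contrary to the remark.

Finally, a limit set of a solution $y$ cannot contain two equilibria. Otherwise we are in case (+), and $y$ passes back and forth between neighborhoods of two constants. The comparison principle then provides rational $s,s'>0$ with $y(t+s')<y(t)<y(t+s)$ for all large $t$. A common multiple of $s,s'$ gives a contradiction. The last claim now follows from (B3) and the absence of homoclinic orbits. ∎

## 3 Interpolation and adjacent neighbors

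In this section we prove theorem 1.2. We construct heteroclinic solutions from a boundary value problem in time. The initial condition bounds the zero number from above, and the terminal condition bounds it from below. Planar families of orbits with constant linking number appear, for compositions of twist maps, in the work of Le Calvez [LC99].

Fix a level $m\ge1$. For entire solutions we write $y\sim v$ if $y=v$ or $z(y_t-v_t)\equiv m$. By (2.1), this relation passes to limits.

**3.1 Lemma.** *Let $\varphi=0$, or let $\varphi$ be regular with $z(\varphi)=m$.*

*(i) There is a subspace $E\ni\varphi$ of $X$, of dimension $m+1$, such that $z\le m$ on $E\setminus\{0\}$.*

*(ii) There is a bounded linear map $L:X\to\mathbb R^{m-1}$ with $L\varphi=0$, such that $z\ge m$ on $\ker L\setminus\{0\}$.*

**Proof:** Write $\varphi=hP$, where $P$ is a polynomial of degree at most $m$, and $h$ is continuous without zeros. The products of $h$ with all polynomials of degree at most $m$ form the space $E$.

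For continuous $h>0$ put $L_h\psi=(\int_{-1}^0\theta^jh\psi\,d\theta)_{0\le j\le m-2}$. Nonzero elements of $\ker L_h$ change sign at least $m-1$ times, so they satisfy $z\ge m$. The vectors $L_h\varphi$ form a convex set. Suppose it misses the origin. Separation then yields a nonzero polynomial $P$ of degree at most $m-2$ with $P\varphi\ge0$. This is impossible, because $\varphi\neq0$ changes sign at least $m-1$ times. ∎

We cut off $f$ as follows. Let $\chi$ be smooth and bounded, with $0\le\chi'\le1$, and equal to the identity on $[-K,K]$. With the sign of the feedback, put
$$\tilde f(y,\eta)=f(\chi(y),\chi(\eta))-2(y-\chi(y))\pm(\eta-\chi(\eta)).\tag{3.1}$$
Then $\tilde f$ satisfies the same assumption (+) or (−), and lemma 2.2 applies to all differences with one constant $\Lambda$. The new equation is a bounded perturbation of the stable linear equation
$$\dot w(t)=-2w(t)\pm w(t-1).\tag{3.2}$$
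All its solutions are therefore bounded in forward time. The next two statements concern $\tilde f$.

**3.2 Proposition.** *Let $v\sim\tilde v$ be bounded entire solutions. For every $\zeta\in\mathbb R^2$ there is an entire solution $y$ such that*
$$\Pi y_0=\zeta,\qquad y\sim v,\qquad y\sim\tilde v.$$
*For $\zeta\to\Pi v_0$, any such solutions converge to $v$.*

**Proof:** Fix $T\ge5$. By lemma 3.1, choose $E$ and $L$ such that
$$(\tilde v-v)_{-T}\in E,\qquad L(\tilde v-v)_T=0.$$
For $\psi\in E$, let $y$ be the solution with $y_{-T}=v_{-T}+\psi$. Define
$$\Phi(\psi)=\big(L(y-v)_T,\ \Pi(y-v)_0\big)\in\mathbb R^{m-1}\times\mathbb R^2.$$

The continuous map $\Phi$ is a bounded perturbation of the corresponding linear map for (3.2). That linear map is injective. Indeed, a nonzero kernel element would give a solution with $z(w_t)=m$ on $[-T,T]$ and $\Pi w_0=0$, contrary to (B1). Since $\dim E=m+1$, it is invertible. By Brouwer's theorem, $\Phi$ is surjective.

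We obtain a solution $y^T$ with $\Pi y^T_0=\zeta$, for which both $y^T-v$ and $y^T-\tilde v$ start in $E$ and end in $\ker L$. Each of these differences therefore vanishes, or has zero number $m$ throughout $[-T,T]$.

Let $w^T=y^T-v$. Suppose $\|w^T_0\|\to\infty$ along a sequence $T\to\infty$. By (2.4), a subsequence of $w^T/\|w^T_0\|$ converges to a nonzero entire solution $w$ of (3.2). It satisfies $z(w_t)\equiv m$, by (2.1), and $\Pi w_0=0$. This again contradicts (B1). So $\|w_0^T\|$ remains bounded. By (2.4), a subsequence of $y^T$ converges to the desired solution.

The same compactness argument applies to entire solutions $y\sim v$ with $\Pi y_0\to\Pi v_0$. By (B1), their only possible limit is $v$. ∎

**3.3 Lemma.** *Let $o$ be a periodic orbit of level $m$. Let $y\notin o$ be entire, with $y\sim v$ for some $v\in o$. Then $y\sim\tilde v$ for all $\tilde v\in o$. In particular, $\Pi y_t$ never meets $\Pi o$.*

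**Proof:** In forward time, $y$ converges to a critical element $r$. If $r\ne o$, then (2.3) shows that $y-\tilde v$ and $y-v$ eventually have the same zero number. If $r=o$, we use lemma 2.3 and (2.2). In either case $z(y_t-\tilde v_t)\ge m$ for all $t$.

If $y$ is bounded backward in time, the same argument gives $z(y_t-\tilde v_t)\le m$. Otherwise $\|y_{t_n}\|\to\infty$ for some $t_n\to-\infty$. By (2.4) and (2.1), the normalized histories $(y-v)_{t_n}$ have a regular limit with zero number $m$, along a subsequence. The normalized histories $(y-\tilde v)_{t_n}$ have the same limit. So the upper bound holds here too. ∎

**Proof of theorem 1.2:** Lemma 2.4 gives the first assertion, and excludes connections in both directions. For hyperbolic $p\leadsto q$, (2.5) gives $i(p)\ge z(p,q)\ge d(q)\ge i(q)$. Equality throughout would make $q$ an equilibrium whose index is the level $i(p)>0$. This contradicts (1.4). It remains to prove the adjacency criterion.

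*Nested ranges.* Let $o$ enclose $c$, and put $m=\ell(o)$. Suppose first that a periodic orbit $r$ of level $m$ lies between them. Then $z(r,c)=z(r,o)=m$, by lemma 2.1. By (2.3), any solution which connects $c$ and $o$ has constant zero number relative to every solution on $r$. Its projection avoids $\Pi r$. This is impossible, because $\Pi r$ separates $\Pi c$ from $\Pi o$.

Conversely, let $c$ and $o$ be adjacent. Use the cut-off (3.1) with $I(o)\subset[-K,K]$. Choose $v\in o$, $\tilde v\in c$, and any point $\zeta$ inside $\Pi o$ and outside $\Pi c$. Let $y$ be given by proposition 3.2. By lemma 3.3, $\Pi y_t$ stays inside $\Pi o$. So $y$ is a bounded entire solution of the original equation.

Let $r$ be its forward or backward limit, and suppose $r\ne c,o$. Then $o$ encloses $r$, and $z(r,c)=m$ by (2.3). By lemma 2.1, one of $r,c$ encloses the other and has level $m$. Adjacency excludes that $r$ encloses $c$. If $c$ encloses $r$, then $\Pi y_t$ must cross $\Pi c$, contrary to lemma 3.3.

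Both limits of $y$ therefore belong to $\{c,o\}$. They are distinct, because $y\notin c\cup o$ and there are no homoclinic orbits.

*Disjoint ranges.* Here the feedback is positive, and the argument is classical; compare [DH91]. Let $I(p)$ lie below $I(q)$. An equilibrium in the gap blocks any connection, by the comparison principle.

If there is none, fix $v\in p$, $\tilde v\in q$, and a value $\eta$ in the gap. Some initial history on the segment from $v_{-T}$ to $\tilde v_{-T}$, at time $-T$, produces a solution with $y(0)=\eta$. For $T\to\infty$ we obtain an entire solution with $v\le y\le\tilde v$ and $y(0)=\eta$.

A limit $r\ne p,q$ of $y$ would satisfy $z(r,p)=z(r,q)=0$. Its range would lie in the gap and contain an equilibrium. So $y$ connects $p$ and $q$, as before. ∎

## 4 Patterns: the parity of enclosure

In this section we prove theorem 1.4(i). We assume (1.2) to be dissipative and hyperbolic.

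**4.1 Lemma.** *There are only finitely many critical elements.*

**Proof:** The equilibria are simple zeros of $f(y,y)$ in a compact interval. Suppose there are distinct periodic orbits $r_n$, with a Hausdorff limit $\Omega\subset\mathcal A$. By lemma 2.4, $\Omega$ contains a critical element $r$.

The orbits $r_n\ne r$ come arbitrarily close to $r$, and they leave any small isolating neighborhood of $r$. Limits of their entry and exit points give two solutions in $\Omega\setminus r$, which converge to $r$ forward and backward in time, respectively.

The difference of any two distinct solutions in $\Omega$ is eventually regular, and is a limit of differences on $r_n$. Its final zero number therefore equals $\ell(r_n)$, for large $n$. Apply this to our two solutions and their asymptotic phases. Lemma 2.3 gives $d(r)\le\ell(r_n)\le i(r)$, which contradicts (1.4). ∎

**4.2 Lemma.** *Let $c$ be a critical element, and $m\ge1$ a level. Then $d(c)>m$ if, and only if, the number of periodic orbits of level $m$ which enclose $c$ is odd.*

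**Proof:** We use induction on that number. Suppose it is zero, but $d(c)>m$. Choose $K$ in (3.1) so large that solutions which start near $\mathcal A$ are unaffected by the cut-off.

Fix $v\in c$. Proposition 3.2 provides $y\sim v$ such that $\Pi y_0$ lies outside $\Pi c$ and $y_0$ is close to $v_0$. For $t\ge0$, this $y$ solves the original equation. It converges to a critical element $r$.

Suppose $r=c$, and let $\tilde v$ be the asymptotic phase. Lemma 2.3 gives $z(y_t-\tilde v_t)\ge d(c)>m$. Hence $\tilde v\ne v$, and $y\sim v$ forces $\ell(c)=m$. But then lemma 3.3 gives $y\sim\tilde v$, a contradiction.

So $r\ne c$ and $z(r,c)=m$. One of $r,c$ encloses the other and has level $m$. By lemma 3.3, $c$ cannot enclose $r$. Thus $r$ encloses $c$, contrary to our assumption. This starts the induction.

Now let $o$ be the innermost orbit of level $m$ which encloses $c$. By theorem 1.2, $c$ and $o$ are connected. By (2.5), the target satisfies $d\le m$. The source satisfies $i\ge m$, and hence $d>m$, by (1.4). So exactly one of $d(c),d(o)$ exceeds $m$. Since $o$ is enclosed by one orbit of level $m$ fewer than $c$, the induction is complete. ∎

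**Proof of theorem 1.4(i):** Draw a point for each equilibrium, and a circle with diameter $I(r)$ for each periodic orbit $r$. For a complementary region $R$, let $S(R)$ be the set of levels which occur an odd number of times among the circles surrounding $R$.

Choose an element $c$ which is a point of $R$ or an inner boundary circle of $R$. It exists by lemma 2.1(iii). Lemma 4.2 gives
$$S(R)=\{\text{levels } m:\ 1\le m<d(c)\}.\tag{4.1}$$
Hence there is a unique integer $a(R)\ge0$, not a level, such that $S(R)$ consists of the positive levels below $a(R)$. We take $a(R)$ as the weight.

Crossing a circle $o$ of level $\ell$ changes $S$ by the single element $\ell$. The two weights along $o$ are therefore $\ell\pm1$. By (4.1) and (2.2), the outer weight is $\ell+1$ exactly when $i(o)=\ell$.

By (4.1) and (1.4), the Morse index of an equilibrium equals the weight of its region. The only exceptions are stable equilibria in case (+), whose regions have weight 1. The unbounded region has weight 1 in case (+), and weight 0 in case (−).

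In case (+), dissipativeness and the comparison principle imply $yf(y,y)<0$ for large $|y|$. So the equilibria are $e_0<\dots<e_{2k}$, and those with even subscripts are the stable ones. At the extrema of a periodic solution $v$, monotonicity gives
$$f(\min v,\min v)<0<f(\max v,\max v).$$
Equality is excluded by lemma 2.1(ii). The first and last enclosed equilibria therefore have odd subscripts.

We have obtained a pattern of the required sign. Theorem 1.2 identifies its graph with the connection graph. ∎

## 5 Realization: the pendulum limit

In this section we prove theorem 1.4(ii) and corollary 1.5. With the sign of the given pattern, we consider
$$\varepsilon\dot y(t)=-y(t)\pm y(t-1)+\tfrac12\varepsilon^2g(y(t)).\tag{5.1}$$
This scaling is known from amplitude equations for long delays [Ka89, GP96]. We show that *all* periodic orbits of (5.1), for small $\varepsilon>0$, come from the pendulum
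$$V''+g(V)=0.\tag{5.2}$$

Let $T$ denote the minimal period of a closed orbit of (5.2), as a function of the energy $H$. Call $T$ *resonant* if $2/T$ is a level. The following lemma is a variant of Rocha's realization of period maps [Ro07].

**5.1 Lemma.** *For each positive or negative pattern there is $g\in C^2$, with $g'$ and $g(V)+V$ bounded, which has the following properties.*

*(i) For a positive pattern, the points correspond to the zeros of $g$. For a negative pattern, $g$ is odd, the point is $0$, and all closed orbits are symmetric about $0$. At these points, $g'\ne(\pi m)^2$ for all levels $m$.*

*(ii) The circles correspond to the closed orbits with resonant period, with the same nesting and with level $2/T$. On these orbits $dT/dH\ne0$.*

**Proof:** We build the potential $G=\int g$ from the inside out. A *well* is a $C^3$ potential on a compact interval which attains its maximum $H_0$ only at the two end points, with nonzero slopes. Continue both walls monotonically, and let $W(H)$ be the width at height $H$. For $H\ge H_0$,
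$$T(H)=T_0(H)+\sqrt2\int_{H_0}^H\frac{W'(s)}{\sqrt{H-s}}\,ds,\qquad T_0(H)=\sqrt2\int_{\rm well}\frac{dV}{\sqrt{H-G(V)}}.$$
Here $T_0'<0$ for $H>H_0$, and $T_0\to0$ as $H\to\infty$. Suppose $T(H_0)$ is not resonant. We have two ways to continue the well.

To lower the period, let $W'$ drop to a small constant $\delta$, within an energy interval of length $\delta$. For $\delta\to0$, $T$ converges to $T_0$ locally uniformly, and in $C^1$ away from $H_0$. So $T$ crosses the next lower resonant value transversely, before it meets any other. We stop just beyond that crossing.

To raise the period, take any continuation and add $\Lambda(H-H_0)^3$ to $W'$. This adds a positive multiple of $\Lambda(H-H_0)^{7/2}$ to $T$. For large $\Lambda$, the next higher resonant value is crossed in the same manner. Both constructions can be kept symmetric.

Start with a quadratic well for each point $e_1,e_3,\dots$, or for the single point of a negative pattern. Choose it such that $|2/T-a|<1$, where $a$ is the weight at that point. Passing outwards through a circle, lower the period if the weight increases, and raise it if the weight decreases.

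Wells only have to be joined across points with even subscripts, in regions of weight 1. There $T(H_0)$ exceeds all resonant values. Translate these wells to a common height $H_0$. Join them by low humps, each with a single nondegenerate maximum, and raise the two outer walls slightly above the humps. Each new closed orbit sweeps through an entire old well, so $T\ge T_0$ still exceeds all resonant values.

In the unbounded region, end the two outer walls in such humps. Beyond them let $G$ decrease outwards, eventually with $g'=-1$. For the positive pattern with a single point, take $g(V)=-V$. ∎

**5.2 Theorem.** *Let $g$ be as in lemma 5.1. For all small $\varepsilon>0$, equation (5.1) is dissipative and hyperbolic, and has the given pattern.*

**Proof:** Equation (5.1) is a bounded perturbation of a stable linear equation, and hence dissipative. For the upper sign, its equilibria are the zeros of $g$. For the lower sign, (−) holds when $\varepsilon$ is small. Where $|y|$ is maximal on a periodic solution, we have $yg(y)\ge0$. Periodic solutions are therefore bounded, uniformly in $\varepsilon$.

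*Step 1: The symbol.* Write a periodic solution as $y(t)=V(\omega t)$, where $V$ has period 1. Then (5.1) becomes $AV=g(V)$. The operator $A$ multiplies the $k$-th Fourier coefficient by $A_\varepsilon(2\pi k\omega)$, where
$$A_\varepsilon(\xi)=2\varepsilon^{-2}\big(1+\mathrm i\varepsilon\xi\mp e^{-\mathrm i\xi}\big).$$
Clearly $\operatorname{Re}A_\varepsilon\ge0$. For $\varepsilon\le1\le|\xi|$ we have
$$|A_\varepsilon(\xi)|\ge2\varepsilon^{-2}\big(\sqrt{1+\varepsilon^2\xi^2}-1\big)\ge|\xi|/2.\tag{5.3}$$

Suppose $\omega\ge0$ and $A_\varepsilon(2\pi\omega)$ stay bounded as $\varepsilon\to0$. Then $\pm e^{-2\pi\mathrm i\omega(1+\varepsilon)}=1+O(\varepsilon^2)$. Along a subsequence, therefore,
$$\omega=\frac{m/2+c\varepsilon^2}{1+\varepsilon}\tag{5.4}$$
with a fixed level $m$ and convergent $c$. For frequencies (5.4), Taylor expansion gives
$$A_\varepsilon(2\pi k\omega)\to(\pi km)^2+4\pi\mathrm ikc,\tag{5.5}$$
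locally uniformly in $c$, together with the $c$-derivative. The only exception is even $k$ for the lower sign, where $|A_\varepsilon|\to\infty$. In all cases $|\partial_cA_\varepsilon(2\pi k\omega)|\le4\pi|k|$.

An imaginary characteristic root $\mathrm i\xi$ at an equilibrium $e$ means $A_\varepsilon(\xi)=g'(e)$. If this happened for a sequence $\varepsilon\to0$, then (5.3)–(5.5) would give $g'(e)=(\pi m)^2$. So the equilibria are hyperbolic for small $\varepsilon$.

*Step 2: Limits of periodic orbits.* Consider periodic solutions with minimal periods $1/\omega$, for a sequence $\varepsilon\to0$. We first show $\omega\ge1/6$. For the upper sign this follows from (1.5).

For the lower sign, suppose $y>0$ on an interval of length 3, say $[0,3]$. Then $\varepsilon\dot y(t)\le-y(t-1)<0$ on $[1,3]$. Hence $\varepsilon y(2)>\int_1^2y\ge y(2)$, which is absurd. Negative $y$ is excluded likewise. Since $y$ has two zeros per period, the period is at most 6.

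We may thus apply (5.3) to $AV=g(V)$ and to $AV'=g'(V)V'$. In $L^2$-norms,
$$\tfrac\omega2\|V'\|\le C,\qquad \pi\omega\|V'\|\le\tfrac\omega2\|V''\|\le C\|V'\|.$$
So $\omega$ is bounded. Along a subsequence, $V\to V_0$ in $C^1$, and $U=V'/\|V'\|\to U_0\ne0$ uniformly.

By lemma 2.1(iii), $U_0$ has at most two sign changes per period. It has mean zero, so it cannot also be orthogonal to both $\cos2\pi s$ and $\sin2\pi s$. The first Fourier coefficient of $AU=g'(V)U$ therefore shows that $A_\varepsilon(2\pi\omega)$ is bounded. Hence (5.4) holds, with $m\ge1$.

For the lower sign, the even Fourier coefficients of $V_0$ vanish. So do those of $g(V_0)$, since $g$ is odd. For both signs, (5.5) now yields
$$(m/2)^2V_0''-2cV_0'+g(V_0)=0.$$

If $V_0$ were constant, it would be a point $e$ of the pattern. The first Fourier coefficient of $AU=g'(V)U$ would then give $g'(e)=(\pi m)^2$. So $V_0$ is nonconstant, and multiplication by $V_0'$ shows $c=0$. The derivative $V_0'$ changes sign only twice, so $V_0$ has minimal period 1. Thus $V_0(mt/2)$ is a closed orbit of (5.2) with resonant period $2/m$.

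*Step 3: Unique continuation.* Conversely, fix such an orbit $V_0$. With $\omega$ from (5.4), consider
$$V=(1+A)^{-1}(V+g(V)),\qquad\int_0^1VV_0'=0,\tag{5.6}$$
for $(V,c)\in H^1(\mathbb R/\mathbb Z)\times\mathbb R$ near $(V_0,0)$.

By step 1, the Fourier multipliers of $(1+A)^{-1}$ and their $c$-derivatives are uniformly $O(1/|k|)$, and each of them converges for $\varepsilon\to0$. Hence these compact operators and their $c$-derivatives extend to $\varepsilon=0$, continuously in norm. There, $(V_0,0)$ solves (5.6).

The linearization is Fredholm of index zero. A kernel element $(U,\gamma)$ satisfies
$$(m/2)^2U''+g'(V_0)U=2\gamma V_0',\qquad\int_0^1UV_0'=0.$$
For the lower sign we use here that $U$ has only odd modes, and that $g'(V_0)$ has period $\frac12$. Multiplication by $V_0'$ gives $\gamma=0$. Since $dT/dH\ne0$, the periodic solution $U$ is a multiple of $V_0'$, and so $U=0$.

The implicit function theorem provides a locally unique solution of (5.6), for small $\varepsilon$. By step 2, every periodic solution of (5.1) is a shift of one of these. Their levels are $m$, by (1.5) and (5.4). Their ranges converge to those of the pendulum orbits.

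*Step 4: Hyperbolicity.* Suppose the multiplier 1 of such an orbit is not algebraically simple. Then the variational equation has a solution $U(\omega t)+\beta tV'(\omega t)$, independent of $\dot y$, with $U$ of period 1. Equivalently, $(U,\beta)$ solves the linearization of $AV=g(V)$ with respect to $(V,\omega)$. Subtracting a multiple of $(V',0)$, we obtain a nonzero kernel element for (5.6). This is impossible for small $\varepsilon$.

The second multiplier in the pair $\mu_{m-1},\mu_m$ is therefore real and different from 1. By (B1) and (B2), $\Pi$ maps the two-dimensional Floquet space of this pair isomorphically onto $\mathbb R^2$, at every time. Hence $\mu_{m-1}\mu_m>0$, which excludes $-1$. The gaps in (B2) keep all other multipliers off the unit circle.

Equation (5.1) is thus hyperbolic, with the prescribed nesting and levels. These determine the weights, starting from the unbounded region. This proves the theorem, and with it theorem 1.4(ii). ∎

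**Proof of corollary 1.5:** Let the circle have length 1. As usual, each rotating or frozen wave counts as one vertex, together with its spatial shifts. We use the following results of [FRW04]; see also [FRW12, RFL25].

- A homotopy which preserves the connection graph makes $g$ even in $\partial_xu$.
- The closed orbits of $V''+g(V,V')=0$ then fill annuli. At their boundaries $T\to\infty$, except at centers.
- Saddles of this ODE are stable equilibria of the PDE. A center with limiting period $T$, where $n<1/T<n+1$, has Morse index $2n+1$.
- The waves are the closed orbits with $T=1/n$. They are hyperbolic exactly when $T'\ne0$. Their Morse index is $2n-1$ if $T$ increases outwards, and $2n$ otherwise.
- Two elements are connected exactly when they are adjacent, in the sense of definition 1.1 with level $2n$. Connections lower the Morse index.

Put $1/T=0$ outside the annuli, and assign the weight $2n+1$ to regions where $n\le1/T<n+1$. Saddles and centers alternate, and the first and last equilibria inside a closed orbit are centers. We obtain a positive pattern, whose graph is the connection graph of the PDE. By lemma 5.1, every positive pattern arises, already for $g=g(u)$. Theorem 1.4 now proves the corollary. ∎

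## 6 Discussion

We conclude with some consequences, and with the limits of our results.

Corollary 1.5 leads back to the Neumann attractors of [FR22]. Let $g=g(u)$, and consider the Neumann problem on half the circle. Identify nonconstant equilibria with equal ranges. By [FRW12], this turns its connection graph into the one on the circle. Every graph in corollary 1.5 is therefore encoded by a Sturm permutation. The 21 graphs with at most seven vertices in [RFL25] are also the complete list for positive delayed feedback.

Patterns restrict the periodic orbits themselves. In the dissipative hyperbolic case, lemma 4.2 shows that a stable equilibrium is enclosed by an even number of periodic orbits of each level. The two large orbits of [KV11] are the first instance. Negative patterns with $n$ circles are walks with $n$ steps $\pm2$ which start at 0 and stay nonnegative. There are $\binom n{\lfloor n/2\rfloor}$ of them. The increasing walk gives the Chafee-Infante type of graph, in which each element connects to all those of lower index.

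The proofs also give geometric information. For adjacent periodic orbits of the same level, lemma 2.3 makes $\Pi$ injective on the set of all connecting states. The proof of theorem 1.2 shows that the image is the whole open annulus between the two curves. Hyperbolicity is not needed here.

In the dissipative hyperbolic case, suppose $\mathcal A$ is not a point, and let $a_*$ be the maximal weight. Then $a_*=\max d(r)$ is the maximal dimension of an unstable manifold. By (2.3) and lemma 2.3, differences in $\mathcal A$ have zero number at most $a_*$. The map $L$ of lemma 3.1, for the level $a_*+1$, therefore embeds $\mathcal A$ into a Euclidean space of its own dimension $a_*$.

Three matters are not settled here. First, (2.5) does not always give the direction of a connection, for example between two nonhyperbolic periodic orbits of the same level. Second, we have not treated negative feedback with several equilibria, where (1.4) can fail. Third, corollary 1.5 identifies connection graphs only. We have not shown that equal patterns imply orbit equivalence of the attractors.
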